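\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\de{\delta}
\def\l{\lambda}
\def\s{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\pa{\partial}
\def\vphi{\varphi}
\def\Div{{\rm div}\,}
\def\AC{\mathcal{AC}_\e}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H^{n-1}}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cY{\mathcal Y}
\def\dd{\mathsf d}
\def\Step#1{\medskip\noindent{\it Step #1}:}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Strong stability and a sharp Alexandrov inequality]{Strong stability and a sharp Alexandrov inequality\\ in the Euclidean isoperimetric problem\\ for the Allen--Cahn energy}
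\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen, in every dimension, the stability and rigidity theorems of Maggi and Restrepo for the Allen--Cahn isoperimetric problem. The energy deficit is shown to be comparable to an explicit first order distance from the minimizers. Below the energy of two diffused balls, it is also bounded by the squared $L^2$-norm of the Euler--Lagrange residual. The constants are independent of the width $\e$ of the interface. We deduce $\e$-independent exponential convergence for the diffused volume-preserving mean curvature flow, and a sharp quantitative Alexandrov theorem for sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview} Let $n\ge2$, let $W$ be a double-well potential on $[0,1]$, and set $\Phi(t)=\int_0^t\sqrt W$, $n'=n/(n-1)$, $V=\Phi^{n'}$. This paper concerns the problem
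\[
\Psi(\e,m)=\inf\Big\{\AC(u):u\in H^1(\R^n;[0,1])\,,\ \int V(u)=m\Big\}\,,
\]
where
\[
\AC(u)=\int e(u)\,,\qquad e(u)=\e\,|\nabla u|^2+\frac{W(u)}\e\,.
\]
Scaling reduces everything to $m=1$. We denote by $\cA$ the corresponding class of competitors, and by $\de_\e(u)=\AC(u)-\Psi(\e,1)$ the deficit.

The main theorem of Maggi and Restrepo \cite{MR} says that, for small $\e$, the minimizers are the translations $T_{x_0}U=U(\cdot-x_0)$ of one radial decreasing function $U=U_\e$, the {\it diffused ball}. It also transfers two properties of Euclidean balls to $U$. The first is the stability estimate
\begin{equation}\label{MR stab}
\inf_{x_0}\int|\Phi(u)-\Phi(T_{x_0}U)|^{n'}\le C\sqrt{\de_\e(u)}\,,\qquad\forall u\in\cA\,,
\end{equation}
with $C$ independent of $\e$. The second is an Alexandrov-type theorem: if $\e\ell$ is positive and small, then every non-zero solution of
\begin{equation}\label{residual}
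\cR_\ell(u):=-2\e\Delta u+\frac{W'(u)}\e-\ell\,V'(u)=0
\end{equation}
vanishing at infinity minimizes $\Psi(\e,m)$ for some $m$. These results lead to two questions.

\medskip

\noindent (i) Estimate \eqref{MR stab} involves no derivatives and cannot be reversed. Which distance from the minimizers does the deficit actually measure, uniformly in $\e$?

\medskip

\noindent (ii) The rigidity theorem applies to exact solutions only. If $\cR_\ell(u)$ is small, is $u$ close to a diffused ball, at a linear rate and uniformly in $\e$? The relevant norm for $\cR_\ell(u)$ is the $L^2$-norm, whose square is the dissipation of the gradient flow. For $n\ge4$ this lies below the critical exponent $n-1$ of the regularity theory for mean curvature.

\medskip

We answer both questions.

\subsection{Statement of the main theorem} We first fix our conventions.

\medskip

\noindent{\bf The potential:} As in \cite{MR}, $W\in C^{2,1}[0,1]$ and
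\begin{equation}\label{W}
W(0)=W(1)=0\,,\quad W>0\ \mbox{on }(0,1)\,,\quad W''(0),W''(1)>0\,,\quad \Phi(1)=1\,,
\end{equation}
the wells being critical points of $W$. Constants depending only on $n$ and $W$ are called universal, and $C$ denotes any of them.

\medskip

\noindent{\bf The distance:} We write $r=|x|$, $\hat x=x/r$ and $R=\om_n^{-1/n}$, so that $|B_R|=1$. With $\dd=\e+\min\{1,|r-R|\}$, we set
\[
\cS_\e(u)=\frac1\e\int\Big|\e\,\nabla(u-U)+\big(\sqrt{W(u)}-\sqrt{W(U)}\big)\,\hat x\Big|^2+\int\dd\,(u-U)^2\,.
\]

\noindent{\bf The Alexandrov deficit:} We set $\cD_\e(u)=+\infty$ if $u\notin H^2(\R^n)$, and otherwise
\[
\cD_\e(u)=\min_{\ell\in\R}\,\frac1\e\int\cR_\ell(u)^2\,.
\]

\begin{theorem}[Main theorem]\label{main}
Let $n\ge2$ and let $W$ satisfy \eqref{W}.

\medskip

\noindent{\bf (i)-strong stability:} There are universal constants $\e_0$ and $C$ such that, for $\e<\e_0$ and $u\in\cA$,
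\begin{equation}\label{strong}
\frac{\de_\e(u)}C\le\inf_{x_0\in\R^n}\cS_\e(T_{x_0}u)\le C\,\de_\e(u)\,.
\end{equation}

\noindent{\bf (ii)-sharp Alexandrov inequality:} For every $\kappa>0$ there are positive constants $\e_\kappa$ and $C_\kappa$, depending only on $n$, $W$ and $\kappa$, such that, if $\e<\e_\kappa$, $u\in\cA$ and $\AC(u)\le2\,\Psi(\e,1/2)-\kappa$, then
\begin{equation}\label{alex}
\de_\e(u)\le C_\kappa\,\cD_\e(u)\,.
\end{equation}

\noindent{\bf (iii)-bubbling:} Let $\e_j\to0$ and $u_j\in\cA$ satisfy $\sup_j\mathcal{AC}_{\e_j}(u_j)<\infty$ and $\cD_{\e_j}(u_j)\to0$. Then, along a subsequence, there are an integer $N\ge1$ and unions $E_j$ of $N$ disjoint balls of volume $1/N$ such that
\[
\int|V(u_j)-1_{E_j}|\to0\,,\qquad \mathcal{AC}_{\e_j}(u_j)\to2\,N^{1/n}P(B_R)\,.
\]
\end{theorem}

The threshold in (ii) cannot be raised: for two far apart diffused balls of volume $1/2$, $\cD_\e$ tends to zero while the energy tends to $2\Psi(\e,1/2)$. The power of $\cD_\e$ cannot be increased either: if $u$ is $U$ composed with a volume-preserving linear map of eccentricity $t$, then $\de_\e(u)$ is of order $t^2$ and $\cD_\e(u)={\rm O}(t^2)$. As in \cite{MR}, we need $\e$ to be small. Our constants are obtained by compactness and are not explicit.

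\subsection{Relation of Theorem \ref{main}-(i) to earlier stability estimates} Being two-sided, \eqref{strong} contains every $\e$-uniform stability estimate for this problem, up to constants. We record three of them.

\begin{corollary}\label{cor norms}
If $\e<\e_0$, $u\in\cA$ and $\de=\de_\e(u)\le1$, then, after translating $u$,
\begin{gather*}
\int|\Phi(u)-\Phi(U)|\le C\sqrt\de\,,\qquad \int|\Phi(u)-\Phi(U)|^{n'}\le C\,\e^{1-n'}\de^{n'/2}\,,\\
\int\e|\nabla(u-U)|^2+\frac{(u-U)^2}\e\le\frac{C\,\de}{\e^2}\,.
\end{gather*}
\end{corollary}

The first estimate implies \eqref{MR stab}, and the second improves its rate when $\de\ll\e^2$. Control of gradients was available in \cite{MR} for radial functions uniformly close to $U$, and in \cite{BMR} at the level of the second variation.

If $u$ is the standard diffused version of a smooth set $E$, the first term of $\cS_\e(u)$ tends to $\int_{\pa E}|\nu_E-\hat x|^2$. So \eqref{strong} is the diffused form of the Fusco--Julin inequality \cite{FJ}. We point out that it has no additive error in $\e$. Its proof uses neither symmetrization nor a selection principle. We use a calibration, in the spirit of the relative entropy of Fischer, Laux and Simon \cite{FLS}, but built from $U$ itself. We then apply Fuglede's spectral argument \cite{Fu} to a height function obtained by integrating along rays. For sets, non-parametric versions of this last step are due to Hensel and Laux \cite{HL} and to Figalli and Zhang \cite{FZ}.

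\subsection{Remarks on the Alexandrov inequality} Bonforte, Maggi and Restrepo \cite{BMR} introduced the flow
\begin{equation}\label{flow}
\e\,\pa_tu=-\cR_{\ell(t)}(u)\,,\qquad u(0)=u_0\,,
\end{equation}
where $\ell(t)$ keeps $u(t)$ in $\cA$. They proved exponential convergence to a diffused ball at a rate depending on $\e$. In \cite[Section 1.2]{BMR} they conjectured that the rate is independent of $\e$ if $u_0$ is compactly supported and $\AC(u_0)<2\Psi(\e,1/2)$. We confirm this for data lying a fixed amount below the threshold, with no condition on the support.

\begin{corollary}\label{cor flow}
Let $\e<\e_\kappa$, let $u_0\in\cA$ belong to $W^{2,p}(\R^n)$ for all $p\ge2$, and let $\AC(u_0)\le2\Psi(\e,1/2)-\kappa$. Then there is $x_0\in\R^n$ such that, for all $t\ge0$,
\[
\de_\e(u(t))\le e^{-t/C_\kappa}\,\de_\e(u_0)\,,\qquad\int|V(u(t))-V(T_{x_0}U)|\le C\sqrt{C_\kappa}\,e^{-t/2C_\kappa}\,.
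\]
\end{corollary}

Letting $\e\to0$ in \eqref{alex} gives a statement about sets.

\begin{corollary}\label{cor sets}
Let $n\ge2$, $\kappa>0$, and let $E\subset\R^n$ be a bounded open set of class $C^2$ with mean curvature $H$, $|E|=1$ and $P(E)\le2^{1/n}P(B_R)-\kappa$. Then
\[
P(E)-P(B_R)\le C(n,\kappa)\,\min_{c\in\R}\int_{\pa E}(H-c)^2\,.
\]
\end{corollary}

Corollary \ref{cor sets} is known for $n=2$ \cite{JMPS} and $n=3$ \cite{JMOS}. In all dimensions, Figalli and Zhang \cite{FZ} proved the inequality for $C^1$-sets of small excess. To reach the threshold $2^{1/n}P(B_R)$ they need either a positive lower bound on $H$, to apply \cite{DMMN}, or control in $L^{n-1}$, to apply \cite{JN}; see the remarks after their main theorem. Here neither is required.

Two obstacles arise in the diffused setting. The first is the discrepancy $\e|\nabla u|^2-W(u)/\e$. It is non-positive for entire solutions of the Allen--Cahn equation by Modica's inequality \cite{Mo}. With an $L^2$-residual it was controlled in \cite{RS} for $n\le3$, while \cite{NW} treats all dimensions with a supercritical exponent. We prove an integral form of Modica's inequality, valid with an $L^2$-residual in every dimension (Lemma \ref{modica}). It replaces the usual stress tensor with a non-negative one.

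The second obstacle is that limit interfaces may have multiple layers, so that the Alexandrov theorem for sets of finite perimeter \cite{DM} does not apply. In less singular regimes such layers are studied in \cite{HT,RT}. We isolate the innermost layer by taking a running minimum along lines, and show that it obeys a one-sided curvature bound. This is enough for the Heintze--Karcher argument of Montiel and Ros \cite{MoR}.

\subsection{Organization of the paper} Section \ref{sec cal} constructs the calibration, and section \ref{sec stab} proves Theorem \ref{main}-(i). Section \ref{sec modica} is devoted to the discrepancy. In section \ref{sec local} we prove \eqref{alex} when the deficit is small, by a Caccioppoli-type argument modeled on Allard's \cite{Al1} (see \cite{Wa} for exact solutions of the Allen--Cahn equation). Theorem \ref{main}-(iii) is proved in section \ref{sec global}, and the remaining statements in section \ref{sec end}. The appendix lists the facts quoted from \cite{MR} and \cite{Al2}. It also defines the universal constant $t_0$; we write throughout
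\[
M=M(u)=\{t_0\le u\le1-t_0\}\,,\qquad G_0=\sqrt W\,.
\]

\section{A calibration identity}\label{sec cal}

Let $\e$ be small, $u\in\cA$, and let $\l$ be the multiplier of $U$. We abbreviate $\de=\de_\e(u)$, $\cS=\cS_\e(u)$, and set
\[
h=u-U\,,\qquad\tilde W=W-\e\l V\,,\qquad\cK=\int\dd\,h^2\,,\qquad A_\eta=\{|r-R|<\eta\}\,.
\]
For a function $F$ on $[0,1]$, $F[u|U]=F(u)-F(U)-F'(U)h$. The subscripts $r$ and $\top$ mark radial and tangential components.

\begin{lemma}\label{profile}
There is a Lipschitz function $G$ on $[0,1]$ with $G(0)=G(1)=0$, $|G'-G_0'|\le C\e$, and $\e U'=-G(U)$ for $r\ge R/2$. Moreover, $\e|U'|\le(1+C\e)G_0(U)$ for all $r$.
\end{lemma}

\begin{proof}
Let $r(t)$ be the inverse of $U$, and $g(t)=-\e U'(r(t))$ for $0<t<U(0)$. Then $g$ vanishes at both end-points and
\begin{equation}\label{ode}
(g^2)'=\tilde W'+2(n-1)\,\e\,g/r(t)\,.
\end{equation}
Let $t_1=U(R/2)$ and $t_2=U(R/4)$. Integrating \eqref{ode} over $(t,U(0))$ gives $g^2\le W+\e\l(1-V)$. Integrating over $(0,t)$, $t\le t_2$, gives $|g^2-W|\le C\e(t^2+\int_0^tg)$, hence $g\le Ct$ and $|g^2-W|\le C\e t^2$. Thus $g\le(1+C\e)G_0$ everywhere.

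Integrating over $(t,t_2)$ we now get $|g^2-W|\le C\e(1-t)^2+C(1-t_2)^2$. On $B_{R/2}$ we have $\e^2\Delta(1-U)\ge(1-U)/C$. Comparison with $\sum_i\cosh((y_i-x_i)/C\e)$ on $B_{R/4}(x)$, $|x|=R/4$, yields $1-t_2\le\e(1-t_1)$. Therefore $|g^2-W|\le C\e W$ on $(0,t_1]$, and \eqref{ode} gives $|g'-G_0'|\le C\e$ there. Take $G=g$ on $(0,t_1]$ and $G=g(t_1)G_0/G_0(t_1)$ on $[t_1,1]$.
\end{proof}

In particular $|G-G_0|\le C\e G_0$. Let $\Gamma(t)=\int_0^tG$. Let $\rho:[0,1]\to[-\infty,\infty]$ be the decreasing bijection with $\rho'=-\e/G$ that inverts $U$ on $[R/2,\infty)$. Define $k$ by
\[
(G^2)'=\tilde W'+2(n-1)\,\e\,G\,k\,.
\]
Then $|k|\le C$, and $k=1/\rho$ where $\rho>R/2$. We set
\begin{gather*}
\pi(r,t)=2(n-1)\,G(t)\Big(k(t)-\frac1r\Big)\,,\qquad\pi=\pi(r,u)\,,\qquad\Pi=\int_U^u\pi(r,t)\,dt\,,\\
z=\e\nabla u+G(u)\hat x\,,\qquad L=\frac{|z|^2}\e\,,\qquad w=r-\rho(u)\,.
\end{gather*}

For $s,t\in(0,1)$ and $\eta\ge\e$ we have
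\begin{equation}\label{rho}
\begin{split}
G(t)\,|\rho(t)-\rho(s)|&\le C\,(\e+|\rho(s)-R|)\,|t-s|\,,\\
G(t)\min\{\eta,|\rho(t)-\rho(s)|\}&\le C\,\eta\,|t-s|\,.
\end{split}
\end{equation}
Indeed, if $2\,{\rm Lip}(G)|t-s|\le G(t)$, then both left-hand sides are at most $2\e|t-s|$. Otherwise $G(t)+G(s)\le C|t-s|$, which gives the second bound. The first then follows because $\e+|\rho(t)-R|$ is comparable to $\e\log(1/t(1-t))$, and $a\log(1/a)\le a\log(1/b)+b$ for $a,b>0$. For $r\ge3R/5$ we deduce
\begin{equation}\label{pi}
|\pi(r,t)|\le C\,G(t)\min\{1,|\rho(t)-r|\}\,,\qquad|\pi|\le C\min\{G(u),\dd|h|\}\,,\qquad|\Pi|\le C\,\dd\,h^2\,.
\end{equation}

Let $L_0$ be the first integrand of $\cS$, including the factor $1/\e$. On $\{r>R/2\}$ we have $z=\e\nabla h+(G(u)-G(U))\hat x$, so that
\begin{equation}\label{L L0}
|\sqrt L-\sqrt{L_0}|\le C\sqrt\e\,|h|\quad\mbox{on }\{r>R/2\}\,,\qquad\int_{\{r>R/2\}}L\le C\cS\,.
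\end{equation}
Away from $\pa B_R$ we use instead the densities
\[
\cE=\e|\nabla h|^2+\frac{\tilde W[u|U]}\e\,,\qquad\cF=\e|\nabla h|^2+\frac{h^2(1-|h|)^2}\e+h^2\,.
\]
Outside $A_{\sqrt\e}$ we have $U(1-U)+|U'|\le\e$. Distinguishing whether or not $u$ is within $t_0$ of the well closest to $U$, we see that, outside $A_{\sqrt\e}$,
\begin{equation}\label{far}
\begin{gathered}
\frac{\cF}C\le\e|\nabla h|^2+\frac{(G_0(u)-G_0(U))^2}\e+h^2\le C\cF\,,\\
\frac\cF C-Ch^2\le\cE\le C\cF\,,\qquad\min\{G(u),|h|\}^2\le C\e\cF\,.
\end{gathered}
\end{equation}

\begin{lemma}\label{calibration}
Let $\sqrt\e\le\eta\le R/8$, and let $\chi_\eta$ be a radial cut-off function between $A_\eta$ and $A_{2\eta}$ with $|\chi_\eta'|\le2/\eta$. Then
\begin{gather}
\label{far energy}\int_{A_{2\eta}^c}\cF\le C\cS+\frac C\eta\int_{A_\eta^c}h^2\,,\\
\label{lower}\de\ge\int\chi_\eta L+\frac1C\int(1-\chi_\eta)\cF-\int_{A_\eta}\Pi-\frac C\eta\int_{A_\eta^c}h^2\,,\\
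\label{easy}\de\le C\cS\,,\qquad\cS\le C(\de+\cK)\,.
\end{gather}
\end{lemma}

\begin{proof}
By the chain rule,
\[
L_0=\e|\nabla h|^2+\frac{(G_0(u)-G_0(U))^2}\e+2\,\pa_r\Phi[u|U]-2\,U'\,G_0[u|U]\,.
\]
Multiply by $1-\chi_\eta$ and integrate by parts. Since $|\Phi[u|U]|+|G_0[u|U]|\le Ch^2$, and $\Phi[u|U]\le0$ on $B_{R/2}$, we obtain \eqref{far energy} from \eqref{far}.

On $\{r>R/2\}$, the same computation with $G$, together with $\e U'=-G(U)$, gives $L=\e|\nabla h|^2+2\pa_r\Gamma[u|U]+(G^2)[u|U]/\e$. By the definition of $k$ and by $k(U)=1/r$, this is
\begin{equation}\label{identity}
\cE=L-\Pi-2\,\Div\big(\Gamma[u|U]\,\hat x\big)\qquad\mbox{on }\{r>R/2\}\,.
\end{equation}
The volume constraint and the equation for $U$ give $\de=\int\cE$. Hence
\[
\de=\int\chi_\eta\,(L-\Pi)+2\chi_\eta'\,\Gamma[u|U]+(1-\chi_\eta)\,\cE\,,
\]
and \eqref{lower} follows from $|\Gamma[u|U]|\le Ch^2$, \eqref{pi} and \eqref{far}. Now take $\eta=R/8$. The same identity, \eqref{L L0}, and \eqref{far energy} with $R/16$ give $\de\le C\cS$. Finally \eqref{lower}, \eqref{L L0} and \eqref{far} give $\cS\le C(\de+\cK)$.
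\end{proof}

\section{Proof of the strong stability theorem}\label{sec stab}

We say that $\{(\e_j,u_j)\}_j$, with $u_j\in\cA$, is {\bf centered} if $\e_j\to0$, $\de_{\e_j}(u_j)\to0$, $\cS_{\e_j}(u_j)>0$, $\Phi(u_j)\to1_{B_R}$ in $L^{n'}$, and
\begin{equation}\label{center}
\int V(u_j)\,(4R^2-r^2)_+\,x\,dx=0\,.
\end{equation}
If $\e_j\to0$, $\de_{\e_j}(u_j)\to0$, and no $u_j$ is a translation of $U_{\e_j}$, then suitable translations of the $u_j$ are centered. Indeed, by \eqref{MR stab} we can assume that $V(u_j)\to1_{B_R}$ in $L^1$. Then the maximum points of $x_0\mapsto\int V(T_{x_0}u_j)(4R^2-r^2)_+^2$ tend to $0$, and they yield \eqref{center}.

From now on we drop the index $j$. Along a centered sequence $\int h^2\to0$, because $u^2\le C(W(u)+V(u))$. So $\cS\to0$ by \eqref{easy}.

Given a small $\eta$, let $I=(R-\eta,R+\eta)$, let $\bar w=\max\{-2\eta,\min\{w,2\eta\}\}$, and set
\begin{gather*}
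y(\om)=\int_I\big(\Gamma(u(r\om))-\Gamma(U(r))\big)\,dr\,,\qquad\cY=R^{n-3}\int_{S^{n-1}}y^2\,,\\
\cG=A_\eta\cap\{|z|\le G(u)\,,\ |w|<2\eta\}\,,\qquad\cT=\int_\cG L\,,\qquad\chi=\chi_{R/8}\,.
\end{gather*}

\begin{theorem}[Height estimate]\label{height}
Along a centered sequence, if $\eta=\eta_j\to0$ slowly enough, then
\begin{gather}
\label{h1}\int_{A_{\eta/4}^c}h^2={\rm o}(\eta\cS)\,,\qquad\int_{A_{\eta/2}^c}\cF\le C\cS\,,\\
\label{h2}\cY\le\frac\cT{2n}+{\rm o}(\cS)\,,\qquad\cK\le C\cY+{\rm o}(\cS)\,,\qquad\int_{A_\eta}\Pi\le(n-1)\cY+{\rm o}(\cS)\,,
\end{gather}
and
\begin{equation}\label{h3}
\begin{gathered}
\frac1\e\int\chi\,\big(\pi^2+\bar w^2G(u)^2\big)\le C\cS\,,\qquad\frac1\e\int\chi\,\pi\,G(u)={\rm o}(\sqrt\cS)\,,\\
\frac1\e\int\chi\,\pi\,\bar w\,G(u)=2(n-1)\cY+{\rm o}(\cS)\,.
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
{\it Step one}: We prove \eqref{h1}. For fixed $\eta$, \eqref{far energy} gives $\int_{A_{\eta/2}^c}\cF\le C(\eta)\cS$. So the integral of $h^2$ over $A_\eta^c\cap\{|h|\le1/2\}$ is at most $C(\eta)\e\cS$. The Sobolev inequality for $(1-\chi_{\eta/2})\int_0^{|h|}t(1-t)dt$ gives $|A_\eta^c\cap\{|h|>1/2\}|\le C(\eta)\cS^{n'}$. Hence $\int_{A_\eta^c}h^2={\rm o}(\cS)$ for every fixed $\eta$. A diagonal argument and \eqref{far energy} give \eqref{h1}, with $\eta\ge4\sqrt\e$.

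\Step{two} We approximate $u$ along rays. For $\om\in S^{n-1}$, let
\[
v(r)=u(r\om)\,,\qquad\theta=\int_IL(r\om)\,dr\,,\qquad X=\frac1\e\int_IG(v)^2\,.
\]
Then $\int\theta\le C\cS$. From $X=\e^{-1}\int_IG(v)z_r-\int_I\Gamma(v)'$ we get
\begin{equation}\label{X}
\sqrt X\le1+C\e+\sqrt\theta\,.
\end{equation}
Also $|y|\le C\eta$ and $|y|\le C\int_I(G(U)|h|+h^2)$. Since $|h|\le1$, the latter gives $y^2\le C\int_I\dd h^2$. So $\int y^2\le C\cS$.

We claim that, if $\theta\le\theta_0$ with $\theta_0$ small and universal, then there is a solution $\bar v$ of $\e\bar v'=-G(\bar v)$ such that $D=v-\bar v$ satisfies
\begin{equation}\label{D}
\sup_ID^2+\frac1\e\int_ID^2\le C\theta\,.
\end{equation}
In the variable $r/\e$ we have $v'=-G(v)+z_r$ with $\|z_r\|_{L^2}^2\le\theta$. Let $\bar v$ agree with $v$ at a point where $v=1/2$, if there is one. Otherwise, use the left end-point of $I$ if $v<1/2$, and the right one if $v>1/2$. Moving to the right, $\bar v$ falls below $t_0/2$ within a universal distance, over which Gronwall's lemma gives $|D|\le C\sqrt\theta$. Afterwards $|D|'\le-|D|/C+|z_r|$ as long as $v\le t_0$. For $\theta_0$ small this keeps $v\le t_0$, and it gives the bounds in \eqref{D}. Moving to the left is symmetric.

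Call $\om$ {\it good} if $\theta\le\theta_0$ and $\int_{I\cap\{|r-R|>\eta/4\}}h^2\le\eta/100$, and {\it bad} otherwise. By \eqref{h1}, the bad directions have measure at most $C\cS$. If $\om$ is good, then $\bar v=\rho^{-1}(\cdot-a)$ with $|a|\le\eta/2$. Otherwise we would have $|h|\ge1/2$ on an interval of length $\eta/8$ in $I\cap\{|r-R|>\eta/4\}$.

\Step{three} We collect estimates that hold uniformly on good rays. First, \eqref{D} gives
\begin{equation}\label{X good}
\sqrt X=1+{\rm o}(1)+{\rm O}(\sqrt\theta)\,,\qquad\int_I\big(G(\bar v)|D|+D^2\big)\le C\e\sqrt\theta\,.
\end{equation}
Let $F$ be $\Gamma$ or $V$. The function $F(\bar v)-F(U)$ has constant sign, and its integral over $I$ is $(1+{\rm o}(1))a$. So, for any fixed Lipschitz function $\phi$,
\begin{equation}\label{moment}
\int_I(F(v)-F(U))\,\phi\,dr=\phi(R)\,a+{\rm o}(|a|+\sqrt\theta)\,.
\end{equation}
In particular $y=a+{\rm o}(|a|+\sqrt\theta)$. The exponential decay of the profile gives $\int_I\dd(\bar v-U)^2\le Ca^2$, whence
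\begin{equation}\label{K ray}
\int_I\dd\,h^2\le Ca^2+C\e\theta\,.
\end{equation}

Let $c_0=2(n-1)/R^2$. Since $\rho(\bar v(r))=r-a$, \eqref{rho} and \eqref{pi} give, for $r\in I$ and $t\in[0,1]$,
\begin{equation}\label{pi ray}
|\pi(r,t)-c_0\,a\,G(t)|\le C\eta\,\big(|t-\bar v(r)|+|a|G(t)\big)\,,\qquad G(v)|\bar w-a|\le C\eta|D|\,.
\end{equation}
For $t$ between $U(r)$ and $\bar v(r)$ we have $\pi(r,t)=(c_0+{\rm o}(1))G(t)(r-\rho(t))$, and $r$ lies between $\rho(t)$ and $\rho(t)+a$. By Fubini's theorem these values of $t$ contribute at most $(c_0+{\rm o}(1))a^2/2$ to $\int_I\Pi$. By \eqref{pi ray} and \eqref{X good}, the integral from $\bar v$ to $v$ contributes ${\rm O}(\e(a^2+\theta))$. Thus
\begin{equation}\label{Pi ray}
\int_I\Pi\le\frac{c_0}2\,y^2+{\rm o}(y^2+\theta)\,.
\end{equation}
On bad rays $\int_I(\dd h^2+|\Pi|)\le C\eta^2$. So \eqref{K ray}, \eqref{Pi ray} and \eqref{h1} prove the last two estimates in \eqref{h2}.

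\Step{four} We prove $\cY\le\cT/2n+{\rm o}(\cS)$. By \eqref{h1},
\[
\int_{A_\eta^c}|V(u)-V(U)|\le C\int_{A_\eta^c}\big(G(U)|h|+h^2\big)={\rm o}(\sqrt\cS)\,.
\]
The volume constraint, \eqref{center} and \eqref{moment} then give
\begin{equation}\label{modes}
\Big|\int y\Big|+\Big|\int y\,\om\Big|={\rm o}(\sqrt\cS)\,.
\end{equation}
The spherical gradient of $y$ is $\nabla y=\e^{-1}\int_I r\,G(u)z_\top\,dr$. We split $I$ in three parts. The part where $|z|>G(u)$ contributes at most $C\theta$. Where $|w|\ge2\eta$ we have $G(u)\le Ce^{-\eta/C\e}$, and the contribution is ${\rm o}(\sqrt\theta)$. On the rest we use \eqref{X}. With $\theta_\cG=\int_IL\,1_\cG\,dr$, we find
\[
|\nabla y|\le R\sqrt{\theta_\cG}+{\rm o}(\sqrt\theta)+C\theta\,.
\]
Let $y_2$ be the projection of $y$ on the spherical harmonics of degree at least two, and solve $-\Delta\phi=y_2$ on $S^{n-1}$. Then $2n\|\nabla\phi\|_2^2\le\|y_2\|_2^2$ and $\|\nabla\phi\|_\infty\le C\|y\|_\infty\le C\eta$. Hence
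\[
\|y_2\|_2^2=\int\nabla y\cdot\nabla\phi\le\frac R{\sqrt{2n}}\Big(\int\theta_\cG\Big)^{1/2}\|y_2\|_2+{\rm o}(\cS)\,.
\]
Since $\cT=(1+{\rm o}(1))R^{n-1}\int\theta_\cG$, the claim follows from \eqref{modes}.

\Step{five} We prove \eqref{h3}. On bad rays $|\bar w|+|y|\le C\eta$, and $|\pi|\le C(\eta G(u)+\e)$ because $G|\rho-R|\le C\e$. Using \eqref{X} there, and \eqref{pi ray} on good rays, we get
\[
\frac1\e\int_{A_\eta}(\bar w-y)^2G(u)^2+\big(\pi-c_0\,y\,G(u)\big)^2={\rm o}(\cS)\,.
\]
By \eqref{X}, \eqref{X good}, \eqref{modes} and $|y|\le C\eta$,
\[
\frac1\e\int_{A_\eta}y^2G(u)^2=R^{n-1}\int y^2+{\rm o}(\cS)\,,\qquad\frac1\e\int_{A_\eta}y\,G(u)^2={\rm o}(\sqrt\cS)\,.
\]
This settles the contribution of $A_\eta$ to \eqref{h3}. On ${\rm spt}\,\chi\setminus A_\eta$, \eqref{rho}, \eqref{pi} and \eqref{far} give
\begin{equation}\label{far terms}
|\pi|\le C\sqrt{\e\cF}\,,\qquad|\bar w|\,G(u)\le C\eta\sqrt{\e\cF}\,.
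\end{equation}
We conclude by \eqref{h1}, which also implies $\e^{-1}\int_{A_\eta^c}G(u)^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}-(i)]
The first inequality in \eqref{strong} is in \eqref{easy}. If the second fails, there are $\e_j\to0$ and $u_j\in\cA$ with $j\,\de_{\e_j}(u_j)<\inf_{x_0}\cS_{\e_j}(T_{x_0}u_j)$. Since $\cK\le C(1+\de)$, \eqref{easy} forces $\de\to0$. So we can assume that the sequence is centered, and $\de={\rm o}(\cS)$. By \eqref{lower}, \eqref{h1} and \eqref{h2},
\[
\de\ge\Big(1-\frac{n-1}{2n}\Big)\cT-{\rm o}(\cS)\,.
\]
Hence $\cT={\rm o}(\cS)$, and $\cK={\rm o}(\cS)$ by \eqref{h2}. This contradicts $\cS\le C(\de+\cK)$.
\end{proof}

\section{An integral form of Modica's inequality}\label{sec modica}

In this section $u\in C^\infty_c(\R^n;[0,1])$. Where $\nabla u\ne0$ we set $\nu=\nabla u/|\nabla u|$ and $Y=\nabla^2u\,\nu-(\Delta u)\,\nu$. Given $F\in C^1([0,1];[0,\infty))$, we set
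\[
f=2\e\Delta u-\frac{F'(u)}\e\,,\qquad\xi=\e|\nabla u|^2-\frac{F(u)}\e\,.
\]

\begin{lemma}\label{modica}
On $\{\xi>0\}$ we have $\nabla\xi=(2\e Y+f\nu)|\nabla u|$, and
\[
\e^2\int_{\{\xi>0\}}|Y|^2\le\int_{\{\xi>0\}}f^2\,.
\]
\end{lemma}

\begin{proof}
The formula for $\nabla\xi$ is immediate. Let $H=\Div\nu=-Y\cdot\nu/|\nabla u|$, and let $A$ be the second fundamental form of the level sets of $u$. The field $X=Y/|\nabla u|=\nabla_\nu\nu-H\nu$ satisfies the classical identity
\[
\Div X={\rm tr}\big((\nabla\nu)^2\big)-H^2=|A|^2-H^2\,.
\]
For $s>0$, the function $(\xi-s)_+$ has compact support in $\{\nabla u\ne0\}$. It is at most $\e|\nabla u|^2$, because $F\ge0$. Therefore
\[
\int_{\{\xi>s\}}2\e|Y|^2+f\,Y\cdot\nu=\int\nabla(\xi-s)_+\cdot X\le\int(\xi-s)_+H^2\le\e\int_{\{\xi>s\}}|Y|^2\,.
\]
Apply the Cauchy--Schwarz inequality and let $s\to0$.
\end{proof}

\begin{lemma}\label{quartic}
If $F=(1+\gamma)^2W$ with $\gamma\in[0,1]$, and $q=(\e|\nabla u|-(1+\gamma)G_0(u))_+$, then
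\[
\int_{\{q>0\}}\frac{q^4}{\e\,W(u)}\le C\,\e\int_{\{q>0\}}f^2\,.
\]
\end{lemma}

\begin{proof}
Let $g=(1+\gamma)G_0$. On $\{q>0\}=\{\xi>0\}$ we have
\[
\e\,\pa_\nu q=-g'(u)\,q+\e f/2+\e^2Y\cdot\nu\,,\qquad\e\,q\,|\Div\nu|\le\e^2|Y|\,.
\]
Integrating $\e\,\Div(\phi(u)q^3\nu)$, for any $\phi\in C^1[0,1]$, we obtain
\[
\int\big(\phi'(u)\,\e|\nabla u|-3\phi(u)g'(u)\big)\,q^3\le C\int|\phi(u)|\,q^2\,\big(\e|f|+\e^2|Y|\big)\,.
\]
Take $\phi(t)=\sinh(K(t-1/2))/b(t)$, where $b(t)=(t+s)(1-t+s)$ and $s\in(0,1)$. Then $\phi'\ge K|\phi|$, and $\phi g'\le0$ within $t_0$ of the wells. Since $\e|\nabla u|\ge g(u)$ on $\{q>0\}$, for a large universal $K$ the bracket on the left is at least $\phi'(u)\e|\nabla u|/2\ge q/(Cb(u)^2)$. As $|\phi|\le C/b$, the Cauchy--Schwarz inequality and Lemma \ref{modica} give $\int q^4/b(u)^2\le C\e^2\int_{\{q>0\}}f^2$. Let $s\to0$.
\end{proof}

Now let $\ell\ge0$ and choose $F=W+\e\ell(1-V)$, so that $f=-\cR_\ell(u)$. We set
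\[
m=\e|\nabla u|^2+\frac{F(u)}\e+\xi_+\,,\qquad\Theta(x,s)=s^{1-n}\int_{B_s(x)}m\,.
\]
Notice that $2\e|\nabla u|^2\le m$ and
\begin{equation}\label{m}
e(u)\le m\le e(u)+\ell+\big(\e|\nabla u|^2-W(u)/\e\big)_+\,.
\end{equation}
The tensor $\tilde T=m\,{\rm Id}-2\e\nabla u\otimes\nabla u$ satisfies $0\le\tilde T\le m\,{\rm Id}$, ${\rm tr}\,\tilde T\ge(n-1)m$ and $\Div\tilde T=-f\nabla u+\nabla\xi_+$. So $|\Div\tilde T|\le\tilde f|\nabla u|$, where $\tilde f=|f|+2\e|Y|1_{\{\xi>0\}}$. By Lemma \ref{modica}, $\int\tilde f^2\le9\int f^2$. Testing $\Div\tilde T$ with the position vector on $B_s(x)$ gives the monotonicity formula
\begin{equation}\label{mono}
\pa_s\Theta(x,s)\ge-s^{1-n}\int_{B_s(x)}\tilde f\,|\nabla u|\ge-\Big(\frac{s^{1-n}}\e\int_{B_s(x)}\tilde f^2\Big)^{1/2}\sqrt{\Theta(x,s)}\,.
\end{equation}

\begin{lemma}\label{good points}
Consider $\e_j\to0$, bounded $\ell_j\ge0$, $u_j\in C_c^\infty(\R^n;[0,1])$, $\Lambda_j\to\infty$, radii $s_j\le1$ with $s_j/\e_j\to\infty$, and functions $\beta_j\ge0$. Assume that
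\[
\sup_{j,x}\Theta_j(x,s_j)<\infty\,,\qquad\varsigma_j:=\frac{\Lambda_j}{\e_j}\int\cR_{\ell_j}(u_j)^2+\int\beta_j={\rm o}(s_j^{n-1})\,.
\]
Then there are sets $Z_j$ with $|Z_j|={\rm O}(\e_j\varsigma_j)$ such that, for every sequence $x_j\in M(u_j)\setminus Z_j$:

\noindent{\rm (a)} $\int_{B_s(x_j)}\beta_j\le s^{n-1}$ for $\e_j\le s\le s_j$;

\noindent{\rm (b)} $\Theta_j(x_j,s)\le\Theta_j(x_j,s')+{\rm o}(1)$, uniformly for $\e_j\le s\le s'\le s_j$;

\noindent{\rm (c)} up to subsequences, $u_j(x_j+\e_j\cdot)$ converges in $H^1_{\rm loc}$ to an entire solution $u_\infty$ of $2\Delta u_\infty=W'(u_\infty)$, with $u_j(x_j)\to u_\infty(0)$ and $\e_j\nabla u_j(x_j)\to\nabla u_\infty(0)$. In particular, $\Theta_j(x_j,\e_j)\ge1/C$ for large $j$.
\end{lemma}

\begin{proof}
Write $u=u_1+u_2$, where $(1-\e^2\Delta)u_2=\e\cR_\ell(u)/2$. Then $(1-\e^2\Delta)u_1$ is uniformly bounded, so $u_1(\e\,\cdot)$ is bounded in $C^{1,1/2}(\R^n)$. Moreover $\int u_2^2+\e^2|\nabla u_2|^2\le\e^2\int\cR_\ell(u)^2$. Thus
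\[
\hat\beta=\beta+\frac\Lambda\e\,\big(\tilde f^2+u_2^2+\e^2|\nabla u_2|^2\big)\qquad\mbox{satisfies}\qquad\int\hat\beta\le C\varsigma_j\,.
\]
Let $Z'$ be the set of those $x$ with $\int_{B_s(x)}\hat\beta\ge s^{n-1}$ for some $s\in[\e,s_j]$, and let $s_x$ be the largest such $s$. Then $5s_x<s_j$ for large $j$, and \eqref{mono} on $(5s_x,s_j)$ shows that $\Theta(x,5s_x)$ is bounded. By Vitali's covering lemma, $\int_{Z'}m={\rm O}(\varsigma_j)$. Since $m\ge1/C\e$ on $M$, we get $|Z'\cap M|={\rm O}(\e\varsigma_j)$.

Let $Z_j$ be the union of $Z'\cap M$ and $\{|u_2|+\e|\nabla u_2|>\Lambda^{-1/2}\}$. The latter set has measure at most $2\e\int\hat\beta$. Now (a) is clear, and (b) follows from \eqref{mono}. In (c), the rescalings of $u_1$ converge in $C^1_{\rm loc}$, those of $u_2$ tend to zero in $H^1_{\rm loc}$, and those of $\e\cR_\ell(u)$ tend to zero in $L^2_{\rm loc}$. The last assertion holds because $t_0\le u_\infty(0)\le1-t_0$ and $|\nabla u_\infty|\le C$.
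\end{proof}

\section{The Alexandrov inequality at small deficit}\label{sec local}

By cutting off, mollifying and dilating, every $u\in\cA\cap H^2$ is an $H^2$-limit of functions in $\cA\cap C_c^\infty$. The deficit is continuous, and $\cD_\e$ is upper semicontinuous, under this convergence. In this section and in the next one we can thus assume that $u\in C_c^\infty$.

\begin{theorem}\label{local}
There are universal constants $\e_0$, $\de_0$ and $C$ such that $\de_\e(u)\le C\,\cD_\e(u)$ whenever $\e<\e_0$, $u\in\cA$ and $\de_\e(u)\le\de_0$.
\end{theorem}

\begin{proof}
Otherwise there is a centered sequence with $\cD_\e(u)={\rm o}(\de)$, and thus $\cD_\e(u)={\rm o}(\cS)$. We will show that $\cS={\rm o}(\cS)$. Let $\eta\to0$ slowly, as in Theorem \ref{height}, and let $\cR=\cR_\l(u)$. The definitions of $z$ and $\pi$ give
\begin{equation}\label{EL z}
\cR=-2\,\Div z+\frac2\e\,G'(u)\,z_r-\pi\,.
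\end{equation}
We have $\e\nabla u_r=\pa_rz-G'(u)u_r\hat x+z_\top/r$. Testing \eqref{EL z} with $\zeta u_r$, where $\zeta$ is Lipschitz and supported in $\{r\ge3R/5\}$, we find
\begin{equation}\label{inner}
\int\cR\,\zeta\,u_r=\int\Big(2u_r\,z\cdot\nabla\zeta-L\,\pa_r\zeta-\pi\,\zeta\,u_r\Big)+{\rm O}\big(\|\zeta\|_\infty\,\cS\big)\,.
\end{equation}
The error term is the integral of $\zeta(2|z_\top|^2-(n-1)|z|^2)/\e r$.

\Step{one} We prove that
\begin{equation}\label{R small}
\frac1\e\int\cR^2={\rm o}(\cS)\,.
\end{equation}
Take $\zeta=\chi$ in \eqref{inner} and substitute $\e u_r=z_r-G(u)$. By \eqref{h3}, and since $\e^{-1}\int|\chi'|G(u)^2\to0$, we get $\int\cR\chi u_r={\rm o}(\sqrt\cS)$. If $\ell$ is optimal in $\cD_\e(u)$, then also $\int\cR_\ell(u)\chi u_r={\rm o}(\sqrt\cS)$. The difference of the two integrals is $(\ell-\l)\int\chi\,\pa_rV(u)$, and $\int\chi\,\pa_rV(u)\to-P(B_R)$. Thus $\ell-\l={\rm o}(\sqrt\cS)$. As $\int V'(u)^2\le C\e$, \eqref{R small} follows.

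\Step{two} Let $Q=\e|\nabla u|/G(u)$, with $Q=0$ where $G(u)=0$. We prove that
\begin{equation}\label{steep}
\int_{\{Q>1+\s\}}\frac{G(u)^2}\e\,Q^4={\rm o}(\cS)\qquad\mbox{for every fixed }\s>0\,.
\end{equation}
Let $q_0=(\e|\nabla u|-(1+C\e)G_0(u))_+$. We have $q_0\le|z|$ on $\{r>R/2\}$. On $B_{R/2}$ we have $q_0^2\le C\e\cF$, by Lemma \ref{profile} and \eqref{far}. So $\int q_0^2\le C\e\cS$.

Let $\gamma$ range over the powers of $2$ in $[\e^{1/2},\e^{1/4}]$, and let $O_\gamma=\{\e|\nabla u|>(1+\gamma)G_0(u)\}$. On $O_\gamma$ we have $\gamma G_0(u)\le2q_0$, so that $\sum_\gamma\gamma^2W(u)1_{O_\gamma}\le Cq_0^2$. Hence, for one of these $\gamma$,
\[
\frac{\gamma^2}\e\int_{O_\gamma}W(u)\le\frac{C\,\cS}{|\log\e|}\,.
\]
Apply Lemma \ref{quartic} with this $\gamma$. Since $\e f^2\le C\e\cR^2+C\gamma^2W(u)/\e$, we obtain \eqref{steep}.

\Step{three} We prove a Caccioppoli-type inequality. Let $p=-\e u_r/G(u)$, and take $\zeta=-\chi\bar w$ in \eqref{inner}. On $\{|w|<2\eta\}$ we have $\nabla\bar w=z/G(u)$, and therefore
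\[
-2u_r\,z\cdot\nabla\bar w+L\,\pa_r\bar w=(1+p)\,L\,.
\]
By \eqref{far terms}, the terms containing $\chi'$ are ${\rm O}(\eta\cS)$. By \eqref{R small} and \eqref{h3}, the left-hand side of \eqref{inner} is ${\rm o}(\cS)$. Using \eqref{h3} and \eqref{h2} for the term containing $\pi$, we arrive at
\[
\int_{\{|w|<2\eta\}}\chi\,(1+p)\,L=2(n-1)\cY+{\rm o}(\cS)\le\frac{n-1}n\,\cT+{\rm o}(\cS)\,.
\]
The negative part of $(1+p)L$ is at most $\s L$ where $Q\le1+\s$, and at most $CG(u)^2Q^3/\e$ elsewhere. By \eqref{steep}, its integral against $\chi$ is ${\rm o}(\cS)$. On $\cG$ we have $p\ge0$. Hence $\cT\le(1-1/n)\cT+{\rm o}(\cS)$, and we conclude that
\begin{equation}\label{cacc}
\int_{A_\eta\cap\{|w|<2\eta\}}(1+p)_+\,L={\rm o}(\cS)\,,\qquad\cK={\rm o}(\cS)\,.
\end{equation}
If $p<-1+\s$ and $Q\le1+\s$, then $\e|\nabla_\top u|^2=(Q^2-p^2)G(u)^2/\e\le C\s L$. We always have $\e|\nabla_\top u|^2\le L$. Also, $|w|<2\eta$ on $A_\eta\cap\{\e\le u\le1-\e\}$. So \eqref{steep} and \eqref{cacc} imply
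\begin{equation}\label{tilt}
\int_{A_\eta\cap\{\e\le u\le1-\e\}}\e|\nabla_\top u|^2={\rm o}(\cS)\,.
\end{equation}

\Step{four} Estimate \eqref{cacc} does not see layers that are far from $\pa B_R$ or have the wrong orientation. We now prove that
\begin{equation}\label{N}
|N|={\rm o}(\e\cS)\,,\qquad\mbox{where}\quad N=M\cap\big(A_{\eta/2}^c\cup\{p\le-1/2\}\big)\,.
\end{equation}
Since $\AC(u)\to2P(B_R)$, the measures $e(u)\,dx$ converge to $2\cH$ restricted to $\pa B_R$, with no loss of mass. For the same reason, $\e|\nabla u|^2-W(u)/\e\to0$ in $L^1$. Let $s_j=\eta^2$. By \eqref{m} with $\ell=\l$, if $\eta\to0$ slowly enough, then
\begin{equation}\label{top scale}
\sup_{\R^n}\Theta(\cdot,s_j)\le2\om_{n-1}+{\rm o}(1)\,,\qquad\sup_{A_{\eta/2}^c}\Theta(\cdot,s_j)\to0\,,
\end{equation}
and $\cS+\int|u-1_{B_R}|^2={\rm o}(s_j^n)$. Let $\beta_j$ be $\Lambda_j$ times the integrand in \eqref{tilt}, extended by zero. By \eqref{R small} and \eqref{tilt}, we can choose $\Lambda_j\to\infty$ so that $\varsigma_j={\rm o}(\cS)$ in Lemma \ref{good points}. It is enough to exclude that there are points $x_j\in N\setminus Z_j$ for infinitely many $j$.

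By (b), (c) and \eqref{top scale}, such points lie in $A_{\eta/2}$, so that $p(x_j)\le-1/2$. We can assume that $\hat x_j\to e_n$. By (a), $u_\infty$ depends only on the last variable, and $u_\infty'(0)>0$. By (b), it has finite energy on $\R$. So it is an increasing transition from $0$ to $1$. Let
\[
E_j(s)=\frac1{|B_s|}\int_{B_s(x_j)}\big|u-1_{\{(x-x_j)\cdot e_n>0\}}\big|\,dx\,.
\]
There is $K$ such that $\lim_jE_j(s\e_j)\le1/8$ for all $s\ge K$, locally uniformly in $s$. On the other hand $E_j(s_j)\ge1/2-{\rm o}(1)$, since $u$ is close to $1_{B_R}$ at scale $s_j$. Let $r_j$ be the first radius larger than $K\e_j$ with $E_j(r_j)=1/4$. Then $r_j\le s_j$ and $r_j/\e_j\to\infty$.

By the Modica--Mortola compactness theorem, a subsequence of $u(x_j+r_j\cdot)$ converges in $L^1(B_1)$ to some $1_F$. By (b) and \eqref{top scale}, $P(F;B_1)\le\om_{n-1}$. By (a), applied to the levels in $[t_0,1-t_0]$, $1_F$ depends only on $x_n$. The average of $|1_F-1_{\{x_n>0\}}|$ over $B_s$ is at most $1/4$ for all $s\le1$. So $1_F$ jumps from $0$ to $1$ across $\{x_n=0\}$, and the perimeter bound leaves no room for other jumps. Hence $E_j(r_j)\to0$, a contradiction.

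\Step{five} We conclude by estimating $u$ near the wells. From \eqref{steep}, \eqref{cacc} and \eqref{N},
\begin{equation}\label{mid}
\int_{M\cap\{r>R/2\}}(1+\e|\nabla u|)\,L+\int_{M\cap B_{3R/4}}\Big(\e|\nabla u|^2+\frac1\e\Big)={\rm o}(\cS)\,.
\end{equation}
Let $\zeta=\chi_1(r)\phi(u)$. Here $\chi_1$ is a cut-off with $\chi_1=0$ for $r\le3R/5$ and $\chi_1=1$ for $r\ge2R/3$. The function $\phi$ equals $1$ on $[0,t_0]$, equals $-1$ on $[1-t_0,1]$, and is affine in between. Test \eqref{EL z} with $\zeta z_r$, using $\nabla z_r=\pa_rz+z_\top/r+G'(u)z_\top/\e$. We obtain
\[
2\int\zeta\,G'(u)\,L\le C\int_M\chi_1\,\e|\nabla u|\,L+C\e\cS+\int\chi_1\,(|\cR|+|\pi|)\,|z|\,.
\]
The last integral is ${\rm O}(\sqrt\e\,\cS)$, by \eqref{R small} and \eqref{pi}. Since $\phi(u)G'(u)\ge1/C$ outside $M$, \eqref{mid} gives $\int_{\{r>2R/3\}}L={\rm o}(\cS)$.

Next, test $\cR=-2\e\Delta h+(\tilde W'(u)-\tilde W'(U))/\e$ with $\chi_2^2\,b(h)$. Here $\chi_2$ is a cut-off between $B_{2R/3}$ and $B_{3R/4}$. The function $b(t)$ equals $t$ for $t\ge-2t_0$, equals $1+t$ for $t\le-1+2t_0$, and is affine in between. On $B_{3R/4}\setminus M$ we have
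\[
2\e\,b'(h)|\nabla h|^2+\frac{\tilde W'(u)-\tilde W'(U)}\e\,b(h)\ge\frac\cF C-Ch^2\,.
\]
Therefore, by \eqref{mid}, \eqref{h1} and \eqref{R small},
\[
\int_{B_{2R/3}}\cF\le{\rm o}(\cS)+C\int_{B_{3R/4}}\big(h^2+\sqrt\e\,\cF+|\cR|\,|h|\big)={\rm o}(\cS)\,.
\]
Finally, \eqref{L L0}, \eqref{far} and \eqref{cacc} give
\[
\cS\le C\Big(\cK+\int_{\{r>2R/3\}}L+\int_{B_{2R/3}}\cF\Big)={\rm o}(\cS)\,.\qedhere
\]
\end{proof}

\section{Resolution of almost critical sequences}\label{sec global}

We prove Theorem \ref{main}-(iii). In this section constants may also depend on the bound for the energy. Let $\ell_j$ be optimal in $\cD_{\e_j}(u_j)$, and set
\[
\cR_j=\cR_{\ell_j}(u_j)\,,\qquad\xi_j=\e_j|\nabla u_j|^2-\frac{W(u_j)}{\e_j}\,,\qquad T(v)=e(v)\,{\rm Id}-2\e\nabla v\otimes\nabla v\,.
\]
Recall that $\Div T(v)=(-2\e\Delta v+W'(v)/\e)\nabla v$.

\Step{one} We describe the limits of the sequence. We call $(E,\mu,T)$ a {\it limit} if, after translations and along a subsequence, $u_j\to1_E$ in $L^1_{\rm loc}$, while $e(u_j)\,dx\rightharpoonup\mu$ and $T(u_j)\,dx\rightharpoonup T$. In this case $|E|\le1$ and $2|D1_E|\le\mu$.

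The Sobolev inequality on unit cubes $Q$ gives
\[
1=\int\Phi(u_j)^{n'}\le C\sup_Q\Big(\int_QV(u_j)\Big)^{1/n}\int\big(|\nabla\Phi(u_j)|+\Phi(u_j)\big)\,,
\]
and the last integral is bounded. So some limit has $|E|>0$. Testing $\Div T(u_j)=\cR_j\nabla u_j+\ell_j\nabla V(u_j)$ with a field $X$ such that $\int_E\Div X\ne0$, we see that $\ell_j$ is bounded. Let $\ell_j\to\ell$.

Now $f_j=2\e_j\Delta u_j-W'(u_j)/\e_j$ satisfies $\int f_j^2\le C\e_j$. Lemma \ref{quartic} with $\gamma=0$ and H\"older's inequality give $\int(\xi_j)_+\to0$. Hence every limit satisfies
\begin{equation}\label{T}
0\le T\le\mu\,{\rm Id}\,,\qquad{\rm tr}\,T\ge(n-1)\,\mu\,,\qquad\Div T=\ell\,D1_E\,.
\end{equation}
Testing with truncations of the field $x$ gives
\begin{equation}\label{poho}
(n-1)\,\mu(\R^n)\le n\,\ell\,|E|\,.
\end{equation}
In particular $\ell>0$, and we set $\varrho=2(n-1)/\ell$.

For cut-off functions $\zeta$ with uniformly bounded gradients we have
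\begin{equation}\label{tails}
\int\zeta^2e(u_j)\le\frac C{\e_j}\int_{M(u_j)}\zeta^2+{\rm o}(1)\,,\qquad\e_j^3\int\zeta^2|\nabla^2u_j|^2\le C\int\zeta^2e(u_j)+{\rm o}(1)\,.
\end{equation}
For the first bound, test $f_j$ with $\zeta^2b(u_j)$, where $b$ is Lipschitz, $b(t)=t$ on $[0,t_0]$ and $b(t)=t-1$ on $[1-t_0,1]$. Then use $e(u_j)\le C/\e_j+(\xi_j)_+$ on $M(u_j)$. The second bound is the usual $H^2$-estimate.

Apply Lemma \ref{good points} with $s_j=1$ and $\beta_j=0$, choosing $\Lambda_j$ so that $|Z_j|={\rm o}(\e_j)$. By \eqref{m}, if $x_j\in M(u_j)\setminus Z_j$ and $s\le1/C$ is fixed, then
\begin{equation}\label{density}
\liminf_j\int_{B_s(x_j)}e(u_j)\ge\frac{s^{n-1}}C\,.
\end{equation}
Fix a limit with $\mu\ne0$, and let $K={\rm spt}\,\mu$. By \eqref{tails}, each $x\in K$ is a limit of such points $x_j$, so $\mu(B_s(x))\ge s^{n-1}/C$. Hence $K$ is compact and $|K|=0$. Up to a null set, $E$ is a bounded open set $\Om$, which is a union of components of $\R^n\setminus K$. By \eqref{T}, $e^{\ell s/2}s^{1-n}\mu(B_s(x))$ is increasing in $s$. So the density $\Theta(x)=\lim_{s\to0}\mu(B_s(x))/\om_{n-1}s^{n-1}$ exists, and it is positive and finite on $K$.

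\Step{two} Suppose that a ball contained in $\Om$ touches $K$ at $0$, with outer normal $e_n$. We write $x=(x',x_n)$ and claim that:

\medskip

\noindent(A) every ball in $\Om$ touching $K$ at $0$ has normal $\pm e_n$ there. Moreover $\Theta(0)\ge2$, and $\Theta(0)\ge4$ if both signs occur;

\noindent(B) for every $s>0$, the measure of the projection of $B_s\cap\{u_j<1/2\}$ on $\{x_n=0\}$ does not tend to zero.

\medskip

Let $(\hat\mu,\hat T)$ be a blow-up of $(\mu,T)$ at $0$, along scales $r_k\to0$. It satisfies \eqref{T} with $\Div\hat T=0$. It is supported in $\{x_n\ge0\}$, and $\hat\mu(B_s)=\Theta(0)\om_{n-1}s^{n-1}$. For decreasing $\phi$ with compact support, testing with $\phi(r)x$ gives
\[
\int\phi\,d\big({\rm tr}\,\hat T-(n-1)\hat\mu\big)+\int r\,|\phi'|\,d\big(\hat\mu-\hat T\hat x\cdot\hat x\big)=0\,.
\]
Both terms are non-negative, so $\hat T\hat x=\hat x\,\hat\mu$. Testing with $\phi(r)e_n$ now shows that $\hat\mu$ is supported in $\{x_n=0\}$. Testing with $\phi(r)x_ne_n$ shows that $\hat T_{nn}=0$.

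Let $v_k=u_{j(k)}(r_k\cdot)$ and $\hat\e_k=\e_{j(k)}/r_k$. We take $j(k)$ so large that $\hat\e_k\to0$, that $e(v_k)$ and $T(v_k)$ (computed with $\hat\e_k$) converge to $\hat\mu$ and $\hat T$, and that the ${\rm o}(1)$-terms of step one vanish after rescaling. We can also require that $\Div T(v_k)\to0$ in $L^1_{\rm loc}$, and that $v_k\to1$ in $L^1_{\rm loc}$ on the blow-up of each of the (one or two) touching balls considered.

Let $\xi_k$ be the discrepancy of $v_k$. Then $T(v_k)_{nn}=2\hat\e_k|\nabla'v_k|^2-\xi_k$, so both $\hat\e_k|\nabla'v_k|^2$ and $\xi_k$ tend to zero in $L^1_{\rm loc}$. Let $\vartheta_k(x')=\int\phi(x_n)e(v_k)\,dx_n$, where $\phi$ is a cut-off equal to $1$ on $[-1,1]$. The horizontal components of $\Div T(v_k)$ give $\nabla\vartheta_k=\Div X_k+b_k$, with $X_k,b_k\to0$ in $L^1_{\rm loc}$. By Allard's lemma (see the appendix), $\vartheta_k\to\Theta(0)$ in $L^1_{\rm loc}$. In particular ${\rm spt}\,\hat\mu=\{x_n=0\}$, which proves the first part of (A).

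By \eqref{tails} and the strong convergence of $\vartheta_k$, the vertical lines meeting $M(v_k)\cap B_{1/2}$ have measure bounded from below. By Chebyshev's inequality, we can keep a set of them, still with measure bounded from below, on which, uniformly,
\[
\vartheta_k\to\Theta(0)\,,\qquad\int_{-1}^1\Big|\hat\e_k(\pa_nv_k)^2-\frac{W(v_k)}{\hat\e_k}\Big|\to0\,,\qquad\hat\e_k^3\int_{-1}^1(\pa_n^2v_k)^2={\rm O}(1)\,.
\]
We can also require that $v_k\to1$ at some point with $-1<x_n<-3/4$ and, if both signs occur, at some point with $3/4<x_n<1$.

Rescale such lines by $\hat\e_k$ around their point in $M(v_k)\cap B_{1/2}$. Every limit is a $C^1$-solution of $(v')^2=W(v)$ with $0<v(0)<1$, and thus a complete transition. So, on these lines, the minimum of $v_k$ over $|x_n|\le2/3$ tends to zero. Each passage between the wells costs at least $2-{\rm o}(1)$, which proves (A). If (B) failed, we could choose $j(k)$ so that these lines have vanishing measure. So (B) holds too.

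\Step{three} Let $0\in K$, and let $\vphi(x')$ be a quadratic form such that $\{x_n<\vphi(x')\}$ is contained in $\Om$ near $0$. We claim that
\begin{equation}\label{visc}
-\Delta\vphi\ge\ell/2\,.
\end{equation}
Suppose not. Set $t(x)=x_n-\vphi(x')$, $q=\nabla\vphi$, $N=\nabla t=(-q,1)$ and $H=-\Div(q/|N|)$. After lowering $\vphi$ by a small multiple of $|x'|^2$, we find $0<\s\ll s$ with the following properties. For $|x'|\le s$ we have $|q|\le1/2$, $|\vphi|\le s/4$ and $2H\le\ell-\s$. Moreover, $\Om$ contains the compact sets
\[
\{|x'|\le s\,,\ -s\le x_n\le-s/2\}\,,\qquad\{s/2\le|x'|\le s\,,\ x_n\ge-s\,,\ t\le\s\}\,.
\]
Choose $a_j\in(-s,-s/2)$ so that the integral of $e(u_j)+1-u_j$ over the disk $\{|x'|<s,\,x_n=a_j\}$ tends to zero. Dropping the index $j$, for $x_n\ge a$ we set
\[
\bar u(x)=\min_{a\le\tau\le x_n}u(x',\tau)=\min_{0\le\tau\le1}u\big(x',a+\tau(x_n-a)\big)\,.
\]
This function is locally semiconcave, and $\pa_n\bar u\le0$. At almost every point where $\pa_n\bar u\ne0$ we have $\bar u=u$ and $\nabla\bar u=\nabla u$, and the absolutely continuous part of $\Delta\bar u$ is at most $\Delta u$. The singular part of $\Delta\bar u$ is non-positive. We apply the formula for $\Div T$ to mollifications of $\bar u$, which are still decreasing in $x_n$, and pass to the limit. This gives
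\begin{equation}\label{super}
\int T(\bar u)e_n\cdot\nabla\phi\ge\int\phi\,|\pa_n\bar u|\,\big(\cR_j+\ell_jV'(\bar u)\big)
\end{equation}
for all Lipschitz $\phi\ge0$ with compact support in $\{x_n>a\}$.

Let $\zeta(x')$ be a cut-off between the disks of radii $s/2$ and $s$, and let $O=\{|x'|<s,\,x_n>a,\,t<\s\}$. We use $\phi=\zeta^2(\s-t)_+$, cut off in an arbitrarily thin layer above $\{x_n=a\}$. Since $|\nabla\bar u(x)|\le\max_{a\le\tau\le x_n}|\nabla u(x',\tau)|$, this layer contributes ${\rm o}(1)$ by the choice of $a$. The term with $\cR_j$ is ${\rm o}(1)$. The term with $\nabla\zeta$ is bounded by the energy of $u$ on $O\cap\{|x'|\ge s/2\}$, because it contains the factor $\pa_n\bar u$; so it is ${\rm o}(1)$ as well. Integrating by parts the term with $\ell_j$, we get
\begin{equation}\label{v1}
\int_O\zeta^2\,\Big(T(\bar u)e_n\cdot N+\ell\,\big(1-V(\bar u)\big)\Big)\le{\rm o}(1)\,.
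\end{equation}

Set $\alpha=\sqrt{W(\bar u)/\e}$, $b=-\sqrt\e\,\nabla\bar u$, and $c=b'+b_nq\in\R^{n-1}$, so that $b=b_nN+(c,0)$. The field $(q,|q|^2)/|N|$ is orthogonal to $N$ and has divergence $-H$. Its scalar product with $\nabla(1-\Phi(\bar u))$ is $\alpha\,c\cdot q/|N|$. Hence
\begin{equation}\label{v2}
\int_O\zeta^2\,\frac{2\alpha\,c\cdot q}{|N|}=2\int_O\zeta^2\,H\,\big(1-\Phi(\bar u)\big)+{\rm o}(1)\,.
\end{equation}
Here we used that $\bar u\to1$ in $L^1(O\cap\{|x'|\ge s/2\})$. This holds because $1-\Phi(\bar u)\le1-\Phi(u(x',a))+\int_a^{x_n}|\pa_n\Phi(u)|$.

Now consider
\[
J:=T(\bar u)e_n\cdot N+\frac{2\alpha\,c\cdot q}{|N|}=\alpha^2+|c|^2-b_n^2|N|^2+\frac{2\alpha\,c\cdot q}{|N|}\,.
\]
Where $b_n=0$, clearly $J\ge0$. Where $b_n>0$, we have $|b|^2-\alpha^2=\xi_j$ and $|\alpha-b_n|N||\le|\alpha-|b||+|c|$. So there
\[
J=\alpha^2-|b|^2+2|c|^2+2\,c\cdot q\,\Big(\frac\alpha{|N|}-b_n\Big)\ge\alpha^2-|b|^2-\frac{(\alpha-|b|)^2}2\ge-2(\xi_j)_+\,.
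\]
Since $V\le\Phi$ and $\ell-2H\ge\s$, \eqref{v1} and \eqref{v2} give $\int_O\zeta^2(1-\Phi(\bar u))\to0$. If $u(x)<1/2$ at a point $x$ close to $0$, then $\bar u<1/2$ on a vertical segment in $O$ of length $\s/2$. So we have contradicted (B), and \eqref{visc} is proved.

\Step{four} We prove that $\Om$ is a disjoint union of balls of radius $\varrho$, and that $\mu(\R^n)=2n|\Om|/\varrho$.

The function $d={\rm dist}(\cdot,K)$ is locally semiconcave on $\Om$. Let $y\in\Om$ be a point where it is twice differentiable. Let $-\kappa_1,\dots,-\kappa_{n-1}$ be the eigenvalues of $\nabla^2d(y)$ on $\nabla d(y)^\perp$; the remaining eigenvalue is zero. Writing $d=d(y)$, we have $1+d\kappa_i\ge0$. Choose principal coordinates in which the nearest point of $K$ is $0$ and $y=-de_n$.

Let $\kappa_i'>\kappa_i$. For $x\in K$ near $0$, let $\tilde y$ have coordinates $\tilde y_i=x_i/(1+d\kappa_i')$ and $\tilde y_n=-d$. Expanding $|x-\tilde y|\ge d(\tilde y)\ge d-\frac12\sum_i\kappa_i'\tilde y_i^2$, we find
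\[
x_n\ge-\frac12\sum_i\frac{\kappa_i'}{1+d\kappa_i'}\,x_i^2+{\rm o}(|x'|^2)\,.
\]
Near $0$, the region below any slightly lower paraboloid misses $K$ and meets $B_d(y)$. So it lies in $\Om$. Applying \eqref{visc} and letting $\kappa_i'\downarrow\kappa_i$, we see that $1+d\kappa_i>0$ and $\sum_i\kappa_i/(1+d\kappa_i)\ge(n-1)/\varrho$. Equivalently,
\[
\sum_i(1+d\kappa_i)^{-1}\le(n-1)(1-d/\varrho)\,.
\]
By the inequalities between means, almost everywhere in $\Om$,
\begin{equation}\label{means}
d<\varrho\,,\qquad\prod_i(1+d\kappa_i)\ge\Big(1-\frac d\varrho\Big)^{1-n}\,,\qquad\Delta d\le-\frac{n-1}{\varrho-d}\,.
\end{equation}

The product in \eqref{means} is the tangential Jacobian of the nearest point projection ${\rm Id}-d\nabla d$ on the level sets of $d$. This map is countably Lipschitz outside a null set, since $\nabla d\in BV_{\rm loc}(\Om)$. By (A), a point $x\in K$ has at most $\Theta(x)/2$ preimages on each level set. Also, $\mu\ge\Theta\,\cH$ on $K$. The area formula thus gives, for almost every $s\in(0,\varrho)$,
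\[
\cH(\Om\cap\{d=s\})\le\Big(1-\frac s\varrho\Big)^{n-1}\frac{\mu(\R^n)}2\,.
\]
Integrating in $s$, $|\Om|\le\varrho\,\mu(\R^n)/2n$. By \eqref{poho} the opposite inequality holds too, so equality holds for almost every $s$.

Let $v=(\varrho-d)^2/2$. By \eqref{means} and semiconcavity, $\Delta v-n$ is a non-negative measure on $\Om$. Let $\phi$ be Lipschitz, non-negative, and zero near $0$. By the coarea formula, the integral of $\phi(d)$ against this measure is a multiple of
\[
\int_0^\varrho\big(\phi'(s)(\varrho-s)-n\phi(s)\big)(\varrho-s)^{n-1}\,ds=0\,.
\]
So $\Delta v=n$ in $\Om$. As $|\nabla v|^2=2v$, taking the Laplacian gives $|\nabla^2v|^2=n$, and hence $\nabla^2v={\rm Id}$. On each component of $\Om$ we thus have $d=\varrho-|x-x_0|$ for some $x_0$, and the component is $B_\varrho(x_0)$.

\Step{five} We exhaust the energy. Suppose that finitely many non-zero limits have been found, with mutually diverging translations. Let $\zeta_j$ be cut-off functions that vanish near the corresponding translates of the sets $K\cup\Om$ and equal $1$ outside fixed larger neighborhoods. If $\int\zeta_j^2e(u_j)$ does not tend to zero, then \eqref{tails} and \eqref{density} produce a further non-zero limit, at diverging distance from the previous ones. Each limit has energy at least $2P(B_\varrho)$, so this can happen only finitely many times.

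When the process stops, the Sobolev inequality for $\zeta_j^2\Phi(u_j)$ shows that no volume is left over. If $N$ is the total number of balls, then $N\om_n\varrho^n=1$, and the energy tends to $2n/\varrho=2N^{1/n}P(B_R)$. This proves Theorem \ref{main}-(iii). \qed

\section{Conclusion of the proofs}\label{sec end}

\begin{proof}[Proof of Theorem \ref{main}-(ii)]
If the statement fails for some $\kappa$, there are $\e_j\to0$ and $u_j\in\cA$ that satisfy the energy bound and have $\de_{\e_j}(u_j)>j\,\cD_{\e_j}(u_j)$. Then $\cD_{\e_j}(u_j)\to0$, and part (iii) applies. Since $2\Psi(\e_j,1/2)\to2\cdot2^{1/n}P(B_R)$, we must have $N=1$. So $\de_{\e_j}(u_j)\to0$ along a subsequence, against Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor norms}]
Translate $u$ so that $\cS\le C\de$. Then $\int h^2\le C\de/\e$, and the third estimate follows from $\e|\nabla h|^2\le2L_0+Ch^2/\e$. Splitting $\R^n$ into $A_s$ and $A_s^c$, with $s=\sqrt\de$, gives $\int h^2\le C\sqrt\de$. Moreover $\int G_0(U)|h|\le C(\e\int h^2)^{1/2}\le C\sqrt\de$. As $|\Phi(u)-\Phi(U)|\le C(G_0(U)|h|+h^2)$, the first estimate follows. The second is obtained by interpolating between $L^1$ and $L^2$.
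\end{proof}

\begin{proof}[Proof of Corollary \ref{cor flow}]
By \cite[Theorem 1.2]{BMR}, \eqref{flow} has a unique solution, with $u(t)\in\cA\cap H^2$. The function $\de(t)=\de_\e(u(t))$ is continuous on $[0,\infty)$, and $-\de'(t)=\mathcal I(t):=\e\int(\pa_tu)^2$ for almost every $t>0$. By \eqref{flow} and \eqref{alex}, $\mathcal I\ge\cD_\e(u(t))\ge\de/C_\kappa$. This gives the first estimate. It also gives $\sqrt{\mathcal I}\le-2\sqrt{C_\kappa}\,(\sqrt\de)'$.

Since $|V'|\le CG_0$, we have $\int|\pa_tV(u)|\le C\sqrt{\mathcal I}$. So $V(u(t))$ converges in $L^1$, and its distance from the limit is at most $C\sqrt{C_\kappa\de(t)}$. By Corollary \ref{cor norms}, the limit is $V(T_{x_0}U)$ for some $x_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sets}]
Fix $W(t)=36\,t^2(1-t)^2$ and $c\in\R$. Since $|\Phi-V|\le CW$, the function $G_c=(W+2\e c(\Phi-V))^{1/2}$ is well defined and Lipschitz for small $\e$, and $G_c=(1+{\rm O}(\e))G_0$. Let $\e v'=-G_c(v)$ with $v(0)=1/2$, and let $d_E$ be the signed distance from $\pa E$, positive outside $E$. We set $u=v(d_E)$ in a fixed tubular neighborhood of $\pa E$, and join it to $1_E$ by a cut-off, with exponentially small errors. In that neighborhood,
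\[
\cR_{2c}(u)=2\,G_c(u)\,\Delta d_E-2c\,G_0(u)\,.
\]
Hence, as $\e\to0$,
\[
\int V(u)\to1\,,\qquad\AC(u)\to2P(E)\,,\qquad\frac1\e\int\cR_{2c}(u)^2\to4\int_{\pa E}(H-c)^2\,.
\]
Dilating both $u$ and $\e$ by a factor tending to $1$ brings $u$ into $\cA$ and preserves these limits. Apply \eqref{alex} and let $\e\to0$.
\end{proof}

\appendix

\section{Auxiliary facts}

\subsection{The potentials} The following bounds are elementary consequences of \eqref{W}; see \cite[Appendix A.3]{MR}. We have $G_0\in C^{1,1}[0,1]$, and $G_0$ is comparable to $t(1-t)$. Moreover,
\[
|W'|+|V'|\le CG_0\,,\qquad|V''|\le C\,,\qquad V\le\Phi\le C(W+V)\,,\qquad t^2\le C(W+V)\,.
\]
We fix a universal $t_0\in(0,1/8)$ such that $W''\ge1/C$ and $G_0'\ge1/C$ on $[0,2t_0]$, while $W''\ge1/C$ and $G_0'\le-1/C$ on $[1-2t_0,1]$.

\subsection{The diffused ball} Besides \eqref{MR stab}, we use the following facts from \cite[Theorems 1.1, 2.1 and 3.1]{MR}, valid for $\e$ below a universal constant. The minimizer $U$ is radial and of class $C^2$, with $0<U<1$ and $U'<0$ for $r>0$. It solves $\cR_\l(U)=0$, and
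\begin{gather*}
\l=\frac{2(n-1)}R+{\rm O}(\e)\,,\qquad\Psi(\e,1)=2P(B_R)+{\rm O}(\e)\,,\qquad\frac1C\le U(R)\le1-\frac1C\,,\\
|U-1_{B_R}|+\e\,|\nabla U|\le C\,e^{-|r-R|/C\e}\,.
\end{gather*}

\subsection{Allard's strong constancy lemma} Let $B\subset\R^{n-1}$ be an open ball, and let $\vartheta_k\ge0$ be bounded in $L^1(B)$. Assume that $\nabla\vartheta_k=\Div X_k+b_k$, where $X_k\to0$ in $L^1(B)$ and $b_k$ is bounded in $L^1(B)$. Then $\{\vartheta_k\}_k$ is precompact in $L^1_{\rm loc}(B)$. See \cite[Section 1]{Al2} and \cite[Section 4]{DDG}.

\end{document}
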